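\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\sui}{\medskip\noindent}

\title{The six swallowtails conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Aicardi and Arnol'd that a generic surface close to a plane in $\RP^3$ has at least six special parabolic points. Our example has none. Its dual is a projective hedgehog without swallowtails, which answers a question of Langevin, Levitt and Rosenberg. We also use the self-duality argument of Guillermou's three cusps theorem to obtain a correct M\"obius theorem for these surfaces: an odd number of planes cut them along three one-sided curves forming a triangle.
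\end{abstract}

\maketitle

\section{Introduction}

This paper settles, in the negative, the conjectured analogue for surfaces of M\"obius' theorem on three inflection points, and proves a statement which holds in its place.

A generic curve close to a line in $\RP^2$ has at least three inflections, as many as a cubic curve. Equivalently, its dual has at least three cusps. The extension of this fact to Legendrian isotopies was proved in the plane by Chekanov and Pushkar'~\cite{CP05} and on the sphere by Guillermou~\cite{G16}.

In~\cite{A96,A97} Arnol'd considers surfaces close to a plane in $\RP^3$. The model is a cubic surface diffeomorphic to $\RP^2$. It has four parabolic curves, and on them six \emph{special points}, where the asymptotic direction is tangent to the parabolic curve. These points, also called godrons or cusps of Gauss, correspond to the swallowtails of the dual surface. Following Aicardi, Arnol'd conjectures that the numbers four and six are minimal among all generic surfaces close to the plane. Panov~\cite{P98} disproved the first half with a surface which has a single parabolic curve, but twelve special points. To our knowledge the second half has remained open, and no example with fewer than six special points was known.

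The weaker question, whether there must be even one special point, is older. Langevin, Levitt and Rosenberg~\cite{LLR88} ask whether there exists a generic projective hedgehog without swallowtails; see~\cite{MM15} for related results. The $h$-principles of Entov~\cite{E99} and \'Alvarez-Gavela~\cite{AG18} remove swallowtails by Legendrian isotopies, but the resulting fronts need not be dual to smooth surfaces.

We prove that \emph{there are generic surfaces, arbitrarily $C^\infty$-close to a plane in $\RP^3$, without any special point} (Theorem~\ref{thm:main}). Another feature of the cubic does persist. Its three real lines lie in a plane and form a triangle. We prove that \emph{every generic surface close to a plane has an odd number of plane sections containing three one-sided curves which cross pairwise exactly once} (Theorem~\ref{thm:triangle}).

\medskip

Our starting point is the following idea of~\cite{G16}. A front in a projectivized cotangent bundle carries a self-dual sheaf whose total cohomology has dimension one. Most contributions to this cohomology come in dual pairs, so one of them must be self-dual and concentrated at a point. Cutting along a curve, by Mayer--Vietoris, then relates this point to the singularities of the front.

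For a surface we take the sheaf which records the cohomology of its intersections with half-spaces. The self-dual points turn out to be the triangular sections. Six curves of bitangent planes leave each of them, and they belong to a graph which can only end at swallowtails. Hence the conjecture is true whenever this graph has no cycle (Corollary~\ref{cor:six}).

In~\cite{G16} the unwanted configurations are excluded because they would allow a deformation of a rigid sheaf. For surfaces the cycles cannot be excluded. We show this by an explicit construction, which is logically independent of the sheaf argument. We cut the surface along a closed one-sided asymptotic curve with twelve corners on the double cover. On one side we build a family of closed curves with positive normal curvature, and we pleat the surface along them so that all parabolic curves become transverse to the asymptotic direction. Closed asymptotic curves on graphs of functions were found by Kovaleva and by Panov (see~\cite{A99,GR24}). Replacing singularities by many parallel folds is an idea which goes back to Eliashberg~\cite{El70}. The new ingredient is a sign condition, Proposition~\ref{prop:band}~(c), which makes it possible to flatten the surface away from the asymptotic curve.

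\medskip

Section~\ref{sec:surf} fixes the notation. In Section~\ref{sec:sheaf} we study the self-dual sheaf and count the triangular sections, and in Section~\ref{sec:bitangent} we describe the graph of bitangent planes. Section~\ref{sec:corr} contains the pleating lemma and Section~\ref{sec:curve} the asymptotic curve. We put them together in Section~\ref{sec:proof}.

\section{Surfaces close to a plane}\label{sec:surf}

A \emph{homogeneous function} is a smooth function $H$ on $\R^3\setminus\{0\}$, or on a cone in it, such that $H(rv)=rH(v)$ for $r>0$. Its Hessian at $v$ contains $v$ in its kernel and defines a quadratic form $\II_H$ on the tangent plane of $\sph$. For $N(v)=|v|$ the form $\II_N$ is positive definite.

If $H$ is odd, it defines a surface
$$
X_H=\{[v:H(v)];\ v\neq0\}\subset\RP^3
$$
whose second fundamental form is $\II_H$, up to a nonzero factor. Every surface $C^1$-close to the plane $X_0$ is of this type. Conversely the surfaces $X_{\lambda H}$, $\lambda>0$, are projectively equivalent and tend to $X_0$ in the $C^\infty$ topology when $\lambda\to0$. So $H$ need not be small.

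For $p\in\R^3$ we define a function on $\sph$ and a plane section of $X_H\simeq\RP^2$ by
$$
h_p(v)=H(v)-\langle p,v\rangle,\qquad C_p=\{h_p=0\}/\pm1 .
$$
The set of $p$ such that $C_p$ is singular is the image of $\nabla H$. It is the dual surface of $X_H$, also called the \emph{projective hedgehog} with support function $H$.

\begin{definition}\label{def:special}
Let $\Delta$ be the determinant of $\II_H$ in local coordinates. A point is \emph{parabolic} if $\Delta=0$. It is \emph{special} if there is a nonzero vector $e\in\ker\II_H$ such that $d\Delta(e)=0$.
\end{definition}

This does not depend on the coordinates. A parabolic point is not special exactly when the tangent plane has a contact of type $A_2$, and the dual surface then has a cuspidal edge. Being special is a closed condition on the $3$-jet of $H$. Hence the absence of special points is open in the $C^3$ topology.

We say that an odd $H$ is \emph{generic} if, for every $p$, the singular points $x_1,\dots,x_r$ of $C_p$ have types $A_{\mu_j}$ with $\sum\mu_j\le3$ and are versally unfolded by the parameter $p$. This means that there are coordinates on $\R^3$ centered at $p$, among which are $c_j$ and $\lambda_{jk}$, such that near a chosen lift of $x_j$ the family takes the form
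\begin{equation}\label{eq:versal}
\pm y^2\pm x^{\mu_j+1}+\sum_{0<k<\mu_j}\lambda_{jk}x^k+c_j .
\end{equation}
Generic functions are open and dense (see~\cite{AGV85}). For them the special points are the points of type $A_3$, that is, the swallowtails of the dual surface.

\section{A self-dual sheaf}\label{sec:sheaf}

In this section and the next one $H$ is odd and generic. The curve $C_p$ is the zero set of a section of the nontrivial line bundle on $\RP^2$, so it represents the nonzero class of $H_1(\RP^2;\Z/2\Z)$. Since any two one-sided curves meet, exactly one connected component of $C_p$ contains a one-sided curve. We call it the \emph{main component}. It also represents the nonzero class.

\begin{definition}
The point $p$ is \emph{triangular} if the main component of $C_p$ is the union of three one-sided simple closed curves which cross pairwise exactly once, at three distinct points.
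\end{definition}

Let $\cor$ be a field. We set $Z=\{(v,p)\in\sph\times\R^3;\ h_p(v)\geq0\}$ and $G=\mathrm{R}q_*\cor_Z$, where $q$ is the projection to $\R^3$. The stalk of $G$ at $p$ is the cohomology of $Z_p=\{h_p\geq0\}$, and $G$ is constructible for the stratification of $\R^3$ by singularity types. We set
$$
a(p)=\dim H^0(G)_p-1,\qquad b(p)=\dim H^1(G)_p .
$$
For $|p|$ large $Z_p$ is a disc, so $a$ and $b$ have compact support.

We use integration with respect to the Euler characteristic with compact support (see~\cite[\S9.7]{KS90}). The dual $\DD a$ of the function $a$ is defined by $\DD a(p)=\int_Ua\,d\chi$, where $U$ is a small open ball around $p$. We have
\begin{equation}\label{eq:intD}
\int \DD a\,d\chi=\int a\,d\chi ,
\end{equation}
as one checks on the characteristic function of a closed simplex.

The first part of the next lemma is the self-duality of $G$, read on the stalks.

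\begin{lemma}\label{lem:dual}
We have $b(p)=\#\pi_0(\{h_p>0\})-1$ and $\int(a-b)\,d\chi=1$.
\end{lemma}
\begin{proof}
The function $h_p$ is odd and nonzero, so $Z_p$ is neither empty nor the whole sphere. Alexander duality gives $b(p)=\#\pi_0(\{h_p<0\})-1$, and the antipodal map exchanges $\{h_p<0\}$ and $\{h_p>0\}$.

The fibers of $Z\to\sph$ are closed half-spaces, so $\mathrm{R}\Gamma_c(\R^3;G)\simeq0$. Hence $\int(1+a-b)\,d\chi=0$. We conclude with $\int_{\R^3}d\chi=-1$.
\end{proof}

\begin{lemma}\label{lem:cut}
Assume that a simple closed curve in $\RP^2$ meets $C_p$ exactly once, transversally and at a smooth point. Then $\DD a(p)=-b(p)$.
\end{lemma}
\begin{proof}
(i) The curve has intersection number one with $C_p$, so it is one-sided. Its lift divides $\sph$ into two closed discs $E$ and $-E$. For $p'$ near $p$ the set $Z_{p'}\cap\partial E$ is an arc. The Mayer--Vietoris sequence gives $a=a^++a^-$ near $p$, where
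$$
a^\pm(p')=\#\pi_0(Z_{p'}\cap\pm E)-1 .
$$

\sui(ii) We lift each singular point $x_j$ of $C_p$ to $E$ and use the coordinates~\eqref{eq:versal}. The stratification is invariant under weighted dilations, so we may compute $\DD a^\pm(p)$ on a small open box. We choose the box so that, whatever the $\lambda_{jk}$, the interval of $c_j$ contains all values for which~\eqref{eq:versal} has a singular zero level.

Fix all coordinates except $c_j$. A closed superlevel set is a deformation retract of the slightly larger ones, so $a^+$ is a right continuous step function of $c_j$. Half-open intervals have Euler characteristic $0$. Hence the integral of $a^+$ over $c_j$ is minus its value near the left end of the interval. For such $c_j$ the part of $Z_{p'}$ near $x_j$ is, up to isotopy, independent of the $\lambda_{jk}$, and it is a deformation retract of the corresponding part of $\{h_p>0\}$.

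We do this for each $j$ and then integrate over the remaining coordinates. Each of the three integrations gives a factor $-1$, so
$$
\DD a^+(p)=-\bigl(\#\pi_0(\{h_p>0\}\cap E)-1\bigr).
$$

\sui(iii) Near $-x_j$ the family is the opposite of~\eqref{eq:versal}. The same argument with $-c_j$ instead of $c_j$ gives the same formula for $a^-$ and $-E$. We add the two formulas and apply Mayer--Vietoris again. The result follows from Lemma~\ref{lem:dual}.
\end{proof}

We need the following theorem of Lins~\cite{L81}. Consider a connected graph embedded in $\RP^2$ in which all vertices have even valence. Then the maximal number of edge-disjoint one-sided circuits equals the minimal number of crossings of the graph with a one-sided closed curve avoiding the vertices.

\begin{lemma}\label{lem:nontri}
If $p$ is not triangular, then $\DD a(p)=-b(p)$.
\end{lemma}
\begin{proof}
The main component $C$ of $C_p$ is a graph with vertices of valence $2$ or $4$, and at most three vertices have valence $4$. A one-sided curve avoiding the vertices crosses $C$ an odd number of times.

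Suppose that this number is always at least three. Then $C$ contains three edge-disjoint one-sided circuits. Any two of them meet, necessarily at a vertex of valence $4$, and no vertex belongs to all three. Hence there are exactly three such vertices, each pair of circuits crosses exactly once, and the circuits use all the edges. So $p$ is triangular, a contradiction.

Therefore some edge of $C$ has the same face on both sides, and a simple closed curve crosses $C$ exactly once. The other components of $C_p$ lie in disjoint discs inside the faces of $C$, so we can make the curve avoid them. Now Lemma~\ref{lem:cut} applies.
\end{proof}

\begin{lemma}\label{lem:tri}
If $p$ is triangular, then $\DD a(p)=-b(p)-1$.
\end{lemma}
\begin{proof}
The other components of $C_p$ are smooth ovals. Each of them adds $1$ to $a$ and to $b$ near $p$. It does not change $\DD a+b$, so we may ignore these ovals.

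The picture on $\sph$ is then homeomorphic to that of the function $v_1v_2v_3$. The set $\{h_p>0\}$ has four components, so $b(p)=3$. They are joined by the six nodes as the vertices of a tetrahedron by its edges, and antipodal nodes give opposite edges. At a nearby point $(c_1,c_2,c_3)$ one edge of the $j$-th opposite pair survives in $Z_{p'}$ if $c_j\neq0$, chosen by the sign of $c_j$, and both survive if $c_j=0$.

In four of the eight open octants the surviving edges form a triangle, and $a=1$. In the other four they form a star, and $a=0$. If some $c_j$ vanishes, they contain a star, and again $a=0$. Hence $\DD a(p)=-4$.
\end{proof}

\begin{theorem}\label{thm:triangle}
For a generic odd $H$ the number of triangular points is odd. In particular some plane cuts $X_H$ into at least four pieces.
\end{theorem}
\begin{proof}
The triangular points are isolated and lie in a compact set. Let $T$ be their number. By~\eqref{eq:intD} and Lemmas~\ref{lem:nontri} and~\ref{lem:tri} we have $\int a\,d\chi=-\int b\,d\chi-T$. Then Lemma~\ref{lem:dual} gives $1=2\int a\,d\chi+T$.
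\end{proof}

\section{Bitangent planes}\label{sec:bitangent}

Let $\Theta\subset\R^3$ be the closure of the set of $p$ such that $C_p$ has exactly two singular points, both ordinary nodes, joined by four arcs of $C_p$. It is a finite graph contained in the double curve of the dual surface. For the cubic surface such sections consist of a line and a conic crossing it twice.

\begin{lemma}\label{lem:graph}
Every vertex of valence one of $\Theta$ is a swallowtail. Every triangular point is a vertex of valence six.
\end{lemma}
\begin{proof}
The vertices of $\Theta$ have type $A_3$, $A_1A_2$ or $3A_1$. Near a point of type $A_1A_2$, one of the two singular points of a bitangent section is isolated or carries a small loop. So this type does not occur on $\Theta$.

At a point of type $3A_1$ the double curve has six half-branches. Each is obtained by smoothing one of the three singular points in one of two ways. Assume that one smoothing of $z$ gives a half-branch of $\Theta$, with nodes $x$ and $y$. If $z$ is in another component, or if it carries a loop, the other smoothing of $z$ also gives a half-branch of $\Theta$.

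Otherwise any two of $x,y,z$ are joined by exactly two arcs. At each node, two of the three pairings of the four half-arcs join arcs coming from different nodes. The two smoothings are two of the three pairings, so at least one of them gives a half-branch of $\Theta$, and the valence is at least three. At a triangular point the bad pairing is the one which goes straight through the node. Then all six smoothings give half-branches of $\Theta$.
\end{proof}

A finite tree with a vertex of valence six has at least six ends. Theorem~\ref{thm:triangle} and Lemma~\ref{lem:graph} thus give the following.

\begin{corollary}\label{cor:six}
If $\Theta$ contains no cycle, then $X_H$ has at least six special points.
\end{corollary}

\section{Pleating}\label{sec:corr}

A \emph{band} is a smooth map $\gamma(s,t)$ from the product of a circle and a compact interval to $\R^3$ such that $\det(\gamma,\gamma_s,\gamma_t)>0$ and $\gamma/|\gamma|$ is an embedding in $\sph$. We view $t$ as a function on the cone over the band which is constant along the rays. For a homogeneous function $H$ we write the pull-back of its Hessian by $\gamma$ as
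$$
\II_H=Q(H)\,ds^2+2M(H)\,ds\,dt+R(H)\,dt^2 .
$$
Thus $Q(H)$ measures the normal curvature of the closed curves $t=\mathrm{const}$. Their curvature in the base is measured by
$$
\kappa=dt(\gamma_{ss})=\frac{\det(\gamma,\gamma_s,\gamma_{ss})}{\det(\gamma,\gamma_s,\gamma_t)} .
$$
Differentiating $t(\gamma(s,t))=t$ twice in $s$ gives $\nabla^2t(\gamma_s,\gamma_s)=-\kappa$. For a function $u(t)$ the Leibniz rule then gives
\begin{align}
\II_{uH}&=u\,\II_H+u'B_H+u''H\,dt^2,\label{eq:leib}\\
Q(uH)&=u\,Q(H)-u'\kappa H,\label{eq:leibQ}
\end{align}
where $B_H$ is a smooth quadratic form which does not depend on $u$.

\begin{proposition}\label{prop:corr}
Let $H$ be a homogeneous function on a band with $t\in[t_0,t_1]$. Assume that $Q(H)>0$ everywhere, and that $\II_H$ is nondegenerate and indefinite for $t=t_0$ and positive definite for $t=t_1$. Then there exists a smooth function $\psi(t)$, vanishing near $t_0$ and $t_1$, such that $H+\psi N$ has no special point on the band.
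\end{proposition}
\begin{proof}
(i) By~\eqref{eq:leib} we have
$$
\II_{H+\psi N}=\tilde Q\,ds^2+2\tilde M\,ds\,dt+(\tilde R+N\psi'')\,dt^2,
$$
where $\tilde Q,\tilde M,\tilde R$ are smooth functions of $(s,t,\psi,\psi')$. They are the coefficients of $\II_H$ when $\psi=\psi'=0$. We choose $\delta>0$ such that $\tilde Q>0$ for $|\psi|+|\psi'|\le\delta$. On this compact set the determinant is
$$
\Delta=\tilde QN\,(\psi''-K),\qquad K=\frac{\tilde M^2-\tilde Q\tilde R}{\tilde QN}.
$$
After decreasing $\delta$ we can find $c>0$ and $t_0<\alpha<\beta<t_1$ such that $K\geq c$ for $t\le\alpha+c$ and $K\le-c$ for $t\geq\beta-c$. Let $L>0$ be a bound for $|K|$.

At a parabolic point we have $|\psi''|=|K|\le L$, and the kernel is spanned by $e=\partial_t-(\tilde M/\tilde Q)\partial_s$. The derivative of $\psi''-K$ along $e$ is
$$
\psi'''-\bigl(K_t+K_\psi\psi'+K_{\psi'}\psi''-(\tilde M/\tilde Q)K_s\bigr).
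$$
At such a point the bracket is bounded by a constant $L'$ which does not depend on $\psi$. So there is no special point if $|\psi|+|\psi'|\le\delta$ and if each $t$ satisfies one of the following conditions:
\begin{itemize}
\item[(a)] $t\le\alpha+c$ and $\psi''(t)\le0$,
\item[(b)] $t\geq\beta-c$ and $\psi''(t)>-c$,
\item[(c)] $|\psi''(t)|>L$ or $|\psi'''(t)|>L'$.
\end{itemize}

\sui(ii) Let $\omega$ be a large multiple of $2\pi/(\beta-\alpha)$. Let $\zeta$ be a smooth function with values in $[0,1]$, supported in $[\alpha,\beta]$ and equal to $1$ on $J=[\alpha+\frac{\pi}{2\omega},\beta-\frac{\pi}{2\omega}]$. We define $\psi_0$ by
$$
\psi_0''(t)=-2L\,\zeta(t)\sin\bigl(\omega(t-\alpha)\bigr),\qquad \psi_0=0\ \text{ for }t\le\alpha .
$$
Then $\psi_0$ and $\psi_0'$ are $O(1/\omega)$, and $\psi_0$ is affine for $t\geq\beta$. We let $\psi$ be the product of $\psi_0$ with a fixed cutoff function, equal to $1$ on $[t_0,\beta]$ and to $0$ near $t_1$.

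For $\omega$ large we have $|\psi|+|\psi'|\le\delta$. To the left of $J$ we have $\psi''\le0$, so (a) holds. Between $J$ and $\beta$ we have $\psi''\geq0$, and beyond $\beta$ we have $\psi''=O(1/\omega)$, so (b) holds. On $J$ the inequality $|\psi''|\le L$ implies $|\psi'''|\geq\sqrt3L\omega$, so (c) holds.
\end{proof}

\section{A closed asymptotic curve}\label{sec:curve}

The aim of this section is the following result.

\begin{proposition}\label{prop:band}
There exist a band $\gamma\colon\R/12\Z\times[-\tau,\tau]\to\R^3$ satisfying $\gamma(s+6,t)=-\gamma(s,-t)$ and an odd homogeneous function $H_0$ on this band such that
\begin{itemize}
\item[(a)] $\II_{H_0}$ is nondegenerate and indefinite everywhere,
\item[(b)] $Q(H_0)>0$ for $t>0$,
\item[(c)] $\kappa H_0\geq0$ everywhere.
\end{itemize}
\end{proposition}

\subsection{A polygon}
Let $g$ be the rotation by $60^\circ$ about the vertical axis followed by the reflection in the horizontal plane. Then $\det g=-1$, $g^3=-\mathrm{id}$, and $-g$ is the rotation by $240^\circ$ about the vertical axis. We define $a_i\in\R^3$, $i\in\Z/12\Z$, by
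$$
a_0=\bigl(\tfrac1{\sqrt2},-\tfrac1{\sqrt2},-1\bigr),\qquad
a_1=\bigl(\tfrac1{\sqrt2},\tfrac1{\sqrt2},-1\bigr),\qquad
a_{i+2}=ga_i .
$$
The longitudes of $a_{-1},a_0,a_1,a_2$ are $-15^\circ,-45^\circ,45^\circ,15^\circ$ and their heights are $1,-1,-1,1$.

The polygon with these vertices projects to a simple closed curve in $\sph$. To see this, set $y=v_3/\sqrt{v_1^2+v_2^2}$. The interior of the edge $a_0a_1$ lies in $\{y<-1\}$ and has longitudes in $[-45^\circ,45^\circ]$. The interior of $a_1a_2$ lies in $\{|y|<1\}$ and has longitudes in $[15^\circ,45^\circ]$. The map $g$ changes the sign of $y$ and adds $60^\circ$ to the longitude. Hence the twelve edges only meet at their common ends.

We set $n_i=a_i\times a_{i+1}$ and $d_i=\det(a_{i-1},a_i,a_{i+1})$. We find $n_0=(\sqrt2,0,1)$, $d_0=d_1=1+\sqrt2\cos15^\circ$ and $d_{i+2}=-d_i$. The vertical component of $n_1$ is $\sin(-30^\circ)$. We will use two facts:
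\begin{gather}
\text{$d_i$ and the height of $a_i$ have opposite signs,}\label{eq:sign}\\
\text{the vertical components of $n_0$ and $n_1$ have opposite signs.}\label{eq:over}
\end{gather}

\subsection{The band}
We set $b_i=\operatorname{sgn}(d_i)(a_{i-1}+a_{i+1})$. Then $b_{i+2}=-gb_i$ and
\begin{equation}\label{eq:transv}
\langle n_{i-1},b_i\rangle=\langle n_i,b_i\rangle=|d_i|>0 .
\end{equation}
Let $\theta$ be a smooth even function of integral one, positive on $]-\varepsilon,\varepsilon[$ and zero elsewhere. We take the piecewise affine function of $s$ with value $a_i+tb_i$ at $s=i$, and we let $\gamma(s,t)$ be its convolution with $\theta$. We write $\gamma(s,t)=\gamma_0(s)+tw(s)$. By construction
\begin{equation}\label{eq:sym}
\gamma(s+2,t)=g\gamma(s,-t).
\end{equation}
We call $[i-\varepsilon,i+\varepsilon]$ a \emph{corner} and $[i+\varepsilon,i+1-\varepsilon]$ a \emph{straight interval}.

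\begin{lemma}\label{lem:band}
For $\varepsilon$ small, and then $\tau$ small, $\gamma$ is a band for $|t|\le\tau$. The function $\kappa$ vanishes over the straight intervals and has the sign of $d_i$ over the interior of the $i$-th corner.
\end{lemma}
\begin{proof}
Let $\phi$ be the convolution of $\theta$ with $\max(0,\cdot)$. For $|s-i|\le1-\varepsilon$ we have
$$
\gamma_0(s)=a_i+(s-i)(a_i-a_{i-1})+\phi(s-i)(a_{i+1}-2a_i+a_{i-1}).
$$
This is an embedded arc in an affine plane which avoids the origin. Since the polygon is simple, $\gamma_0/|\gamma_0|$ is an embedding for $\varepsilon$ small. The formula also gives
$$
\det(\gamma_0,\gamma_0',\gamma_0'')=\theta(s-i)\,d_i .
$$
The same identity holds for $\gamma(\cdot,t)$, with the determinant of the vertices $a_j+tb_j$ in place of $d_i$. This determinant has the sign of $d_i$ for $t$ small.

It remains to see that $D=\det(\gamma_0,\gamma_0',w)$ is positive. On the straight interval after $i$ we have $\gamma_0\times\gamma_0'=n_i$, and $w$ is a convex combination of $b_i$ and $b_{i+1}$. On the $i$-th corner we have $\gamma_0\times\gamma_0'=(1-\phi')n_{i-1}+\phi'n_i+O(\varepsilon)$ with $0\le\phi'\le1$, and $w=b_i+O(\varepsilon)$. In both cases $D>0$ by~\eqref{eq:transv}.
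\end{proof}

We fix such an $\varepsilon$, small enough for the height of $\gamma_0$ to have the sign of the height of $a_i$ on the $i$-th corner. We set $\kappa_0=\kappa(\cdot,0)$. By~\eqref{eq:sym} the function $D$ is $2$-periodic and $\kappa_0(s+2)=-\kappa_0(s)$.

\subsection{The tangent planes}
The next lemma gives the gradient of $H_0$ along $\gamma_0$.

\begin{lemma}\label{lem:x}
There exist a smooth positive $2$-periodic function $\rho$ and a smooth curve $x\colon\R\to\R^3$ such that
\begin{itemize}
\item[(a)] $x'=\rho\,\gamma_0\times\gamma_0'$ and $x(s+2)=-gx(s)$,
\item[(b)] $(\rho D^2)'>0$ on the straight intervals,
\item[(c)] $\langle x,\gamma_0\rangle$ is nonzero and has the sign of $d_i$ on the $i$-th corner.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The straight intervals give two disjoint closed arcs $I_0,I_1$ of $\R/2\Z$. So there is a smooth positive $2$-periodic function $\rho_*$ satisfying (b). Let $\nu$ be the vertical component of $\gamma_0\times\gamma_0'$. It is $2$-periodic, and by~\eqref{eq:over} it has opposite signs on $I_0$ and $I_1$.

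Choose smooth functions $\beta_j\geq0$ on $\R/2\Z$ such that $\beta_j=1$ on $I_j$ and $\nu$ has constant sign on the support of $\beta_j$. For every $\lambda\geq0$ the function $\rho=\rho_*(1+\lambda\beta_j)$ satisfies (b). We can choose $j$ and $\lambda$ such that $\int_0^2\rho\nu\,ds=0$.

\sui(ii) The vector $V=\int_0^2\rho\,\gamma_0\times\gamma_0'\,ds$ is now horizontal. Since $-g$ is a nontrivial rotation about the vertical axis, the equation $-gx_0-x_0=V$ has a solution $x_0$, and its vertical component is arbitrary. We define $x$ by $x(0)=x_0$ and $x'=\rho\,\gamma_0\times\gamma_0'$. We have $x'(s+2)=-gx'(s)$ by~\eqref{eq:sym}, and $x(2)=-gx(0)$. This gives (a).

\sui(iii) Adding $(0,0,-c)$ to $x_0$ subtracts from $\langle x,\gamma_0\rangle$ the product of $c$ and the height of $\gamma_0$. For $c$ large, (c) follows from~\eqref{eq:sign}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:band}]
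(i) For a constant $A>0$ we define the homogeneous function $H_0$ by
$$
H_0(\gamma(s,t))=\langle x(s),\gamma(s,t)\rangle-\tfrac12At^2\kappa_0(s).
$$
We have $x(s+6)=x(s)$ and $\kappa_0(s+6)=-\kappa_0(s)$. Moreover~\eqref{eq:sym} gives $\gamma(s+6,t)=-\gamma(s,-t)$. Hence $H_0$ is well defined and odd.

\sui(ii) We set $\xi(s,t)=\nabla H_0(\gamma(s,t))$ and $m=\langle x',w\rangle=\rho D>0$. The scalar products of $\xi$ with $\gamma$, $\gamma_s$ and $\gamma_t$ are $H_0\circ\gamma$ and its two partial derivatives. Since $\langle x',\gamma_0\rangle=0$, we obtain $\xi=x+tx_1+O(t^2)$, where
$$
\langle x_1,\gamma_0\rangle=0,\qquad \langle x_1,\gamma_0'\rangle=m,\qquad \langle x_1,w\rangle=-A\kappa_0 .
$$
We have $Q(H_0)=\langle\xi_s,\gamma_s\rangle$ and $M(H_0)=\langle\xi_s,\gamma_t\rangle$. For $t=0$ this gives $Q(H_0)=\langle x',\gamma_0'\rangle=0$ and $M(H_0)=m$. So $\II_{H_0}$ has determinant $-m^2<0$ along $t=0$.

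\sui(iii) Write $\gamma_0''=k_0\gamma_0+k_1\gamma_0'+\kappa_0w$. For $t=0$ we find
\begin{align*}
\partial_tQ(H_0)&=\langle x_1',\gamma_0'\rangle+\langle x',w'\rangle
=m'-\langle x_1,\gamma_0''\rangle+\langle x',w'\rangle\\
&=\bigl(m'+\langle x',w'\rangle-k_1m\bigr)+A\kappa_0^2 .
\end{align*}
The bracket does not depend on $A$. The zero set of $\kappa_0$ is the union of the straight intervals. There we have $\gamma_0''=0$ and $\langle x',w'\rangle=\rho D'$, so the bracket is
$$
(\rho D)'+\rho D'=(\rho D^2)'/D>0 .
$$
By compactness we can choose $A$ so large that $\partial_tQ(H_0)>0$ along the whole curve $t=0$.

\sui(iv) We now decrease $\tau$. Then (a) and (b) follow from (ii) and (iii). By Lemma~\ref{lem:x}~(c), for $\tau$ small $H_0$ has the sign of $d_i$ over the $i$-th corner. Together with Lemma~\ref{lem:band} this gives (c).
\end{proof}

\section{Disproof of the six swallowtails conjecture}\label{sec:proof}

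\begin{theorem}\label{thm:main}
There exists a generic odd homogeneous function $H$ without special points. Hence every $C^\infty$-neighborhood of a plane in $\RP^3$ contains a generic surface without special points, and there exists a generic projective hedgehog without swallowtails.
\end{theorem}
\begin{proof}
(i) Let $\gamma$ and $H_0$ be given by Proposition~\ref{prop:band}. The curve $t=0$ divides $\sph$ into two closed discs, which are exchanged by the antipodal map. Let $E$ be the one which contains the part $t>0$ of the band.

We choose smooth functions $u_1,u_2\colon[0,\tau]\to[0,1]$ as follows. The function $u_1$ is nonincreasing, equal to $1$ on $[0,\tau/2]$ and to $0$ on $[3\tau/4,\tau]$. The function $u_2$ is equal to $0$ on $[0,\tau/4]$ and to $1$ on $[\tau/2,\tau]$. For $\eta>0$ we set
$$
H_1=u_1(t)H_0+\eta\,u_2(t)N
$$
on the part $t\geq0$ of the band, and $H_1=\eta N$ on the rest of $E$. This is a smooth homogeneous function over $E$.

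\sui(ii) We claim that $Q(H_1)>0$ for $0<t\le\tau$ when $\eta$ is small. For $0<t\le\tau/4$ we have $H_1=H_0$, and the claim is Proposition~\ref{prop:band}~(b). On the compact set $\tau/4\le t\le\tau/2$ we have $Q(H_1)=Q(H_0)+O(\eta)$, which is positive for $\eta$ small. For $t\geq\tau/2$, formula~\eqref{eq:leibQ} gives
$$
Q(H_1)=u_1Q(H_0)-u_1'\,\kappa H_0+\eta\,Q(N).
$$
The first two terms are nonnegative by Proposition~\ref{prop:band}~(b) and~(c), and the third is positive.

\sui(iii) The form $\II_{H_1}$ is nondegenerate and indefinite for $0\le t\le\tau/4$. It is positive definite for $t\geq3\tau/4$ and on the rest of $E$. So there is no parabolic point in these two regions. We apply Proposition~\ref{prop:corr} to the band $\tau/8\le t\le\tau$. We obtain a function $H_2$ over $E$ which has no special point and coincides with $H_0$ near $\partial E$.

We extend it to $-E$ by $H_2(-v)=-H_2(v)$. Since $H_0$ is odd, the extension coincides with $H_0$ on both sides of $\partial E$, and it is smooth. It has no special point on $\sph$.

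\sui(iv) The absence of special points is an open condition and generic functions are dense. So we can take for $H$ any generic odd function close enough to $H_2$. The surfaces $X_{\lambda H}$ for $\lambda$ small, and the hedgehog $\nabla H(\sph)$, have the required properties.
\end{proof}

By Theorem~\ref{thm:triangle} these surfaces still have a triangular section. By Lemma~\ref{lem:graph} the six curves of bitangent planes which leave it belong to a graph without ends.

\end{document}
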